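\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\cP}{\mathcal P}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\absn}[1]{\|#1\|_{\rm abs}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\range}{range}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\nnz}{nnz}
\DeclareMathOperator{\poly}{poly}

\title{Almost-linear complexity of an Algebraic Multilevel Solver\\
with Bounded Resolvents and Unknown Coarse Grids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
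Algebraic multigrid aims to match a well-designed multigrid method without being
told its coarse grids, coarsening directions or near-kernel. We prove a guarantee
of this kind, up to a subpolynomial factor. Let $A$ be a real $n\times n$ matrix
with condition number $\kappa$, and suppose that for every $\mu>0$ the entrywise
absolute value of $\mu(A+\mu I)^{-1}$ has spectral norm at most $\beta$. We give a
randomized solver that accesses $A$ only through products with $A$ and $A^\top$.
Its setup, and each cycle, cost as much as
$(\beta\log n)^{O(1)}2^{O(\sqrt{\log\kappa})}$ such products. No symmetry, sign
condition or geometry is required. This extends almost-linear solvability from
diagonally dominant matrices to all polynomially conditioned matrices whose
semigroup is bounded in the $1$- and $\infty$-norms. We then prove that $\beta$ is
polylogarithmic for a positive definite matrix whenever small spectral coarse
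spaces exist at every scale of some aggregation hierarchy of polynomial growth and
logarithmic depth, or its shifts admit uniformly convergent V-cycles on such a
hierarchy. The hierarchy is unknown to the solver, and its aggregates may be
arbitrarily anisotropic. In particular, one algorithm solves
$H(\operatorname{div})$, $H(\operatorname{curl})$ and rotated anisotropic diffusion
model problems in $n2^{O(\sqrt{\log n})}$ operations.
\end{abstract}

\noindent\textbf{Key words.} Algebraic multigrid, spectral coarse spaces,
overlapping Schwarz, resolvent estimates, matrix-vector products,
almost-linear-time solvers

\smallskip
\noindent\textbf{MSC codes.} 65F08, 65N55, 68W20

\section{Introduction}

Algebraic multigrid (AMG) is meant to deliver multigrid efficiency from the matrix
alone \cite{XZ}. Its multilevel theory, however, usually starts after the hardest
decisions have been made. The analysis of smoothed aggregation assumes suitable
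aggregates and near-kernel vectors \cite{VBM}. Robust methods in
$H(\operatorname{div})$ and $H(\operatorname{curl})$ use a mesh hierarchy
\cite{AFW} or auxiliary discrete operators. Adaptive and bootstrap methods try to
learn the missing information \cite{aSA,BAMG}, but we know of no bound on their
total work for a broad class of matrices.

Spectral coarse spaces \cite{GenEO} remove part of this difficulty. The LS-AMG-DD
method \cite{LSAMG,KSW} builds them algebraically for symmetric positive definite
(SPD) matrices $A=G^\top G$. Krzysik, Southworth and Al Daas \cite{KSA} proved that
its two-level convergence is governed by a local eigenvalue cutoff. That result
leaves open the cost of solving the system. The coarse problem is solved exactly,
and its size depends on whether the aggregates suit the matrix. One would like to
know that the mere \emph{existence} of good aggregates and small coarse spaces at
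every scale is enough for a black-box method to be fast.

Complete cost guarantees are available for diagonally dominant matrices
\cite{ST,Cohen} and several related classes \cite{KLPSS,BHV}. Enlarging these
classes is one of the directions proposed in \cite[Sec.~2.1]{Simons}. Some
restriction appears necessary, since slight generalizations of Laplacians are
already as hard as general sparse systems \cite{KZ}. For those, a recent algorithm
takes about $n\cdot\nnz(A)$ bit operations \cite{Kelner}.

This paper addresses both questions through the quantity
\begin{equation}\label{eq:beta}
 \beta(A):=\sup_{\mu>0}\bigl\|\,|\mu(A+\mu I)^{-1}|\,\bigr\|_2,
\end{equation}
where the absolute value is entrywise. Our main result
(Theorem~\ref{thm:main}) is that a system with matrix $A$ can be solved, setup
included, at the cost of $(\beta(A)\log n)^{O(1)}2^{O(\sqrt{\log\kappa})}$
matrix-vector products. Diagonally dominant SPD matrices have $\beta(A)=1$. Our
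second result (Theorem~\ref{thm:hidden}) is that the existence of a good hierarchy
forces $\beta(A)$ to be polylogarithmic, whatever the shapes of its aggregates.
The solver never has to find that hierarchy, and it uses no strength of
connection, near-kernel vector, coordinate or Gram factor. These are complexity
results in exact arithmetic. The exponents are large, and we make no claim about
practical performance.

Section~\ref{sec:prelim} fixes the model and recalls two sampling tools.
Section~\ref{sec:general} constructs and analyzes the solver.
Section~\ref{sec:concrete} bounds $\beta(A)$ for several matrix classes.
Section~\ref{sec:compare} compares the results and techniques with earlier work,
and Section~\ref{sec:conclusion} concludes.

\section{Preliminaries}\label{sec:prelim}

\subsection{Background on absolute norms and the cost model}

Throughout, $n\ge3$, unmarked norms are Euclidean or spectral, and $\le$ between
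vectors or matrices is entrywise. The expression $\absn M:=\|\,|M|\,\|$ defines a
norm, and
\begin{equation}\label{eq:schur}
 \|M\|\le\absn M\le\|M\|_F\le\sqrt n\,\|M\|,\qquad
 \absn M^2\le\|M\|_1\|M\|_\infty .
\end{equation}
The last inequality is Schur's test. If $|M|\le U$, then $\|M\|\le\|U\|$. We set
$\beta(A)=\infty$ if $A+\mu I$ is singular for some $\mu>0$. Multiplying $A$ by a
positive scalar does not change $\beta(A)$.

We count exact real arithmetic operations, square roots, comparisons, and draws of
uniform or Cauchy random variables. A product with $A$ or $A^\top$ costs at most
$\mathsf T\ge n$ operations. The notation $\poly(\cdot)$ stands for a polynomial
with absolute degree and coefficients.

\subsection{Background on random sampling}

The next two lemmas are standard, and we include proofs of the forms we need.
The parameter $\Lambda\ge\log_2 n$ controls the failure probability. The first
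lemma is column sampling in the spectral norm \cite{RV}.

\begin{lemma}[Column sampling]\label{lem:sample}
Let $0<\eta\le1$, $0<p\le 1$ and $\Theta=56\Lambda/\eta^2$. Let $X$ have at most
$2n$ rows, $\|X\|\le3$, and columns of squared norm at most $3p/\Theta$. Put
$S=p^{-1/2}\diag(\xi)$, where the $\xi_c$ are independent Bernoulli variables of
mean $p$. Then $\|XS^2X^\top-XX^\top\|\le\eta$, except with probability
$4ne^{-\Lambda}$.
\end{lemma}

\begin{proof}
The matrix Bernstein inequality \cite{Tropp} concerns independent, centered,
symmetric $N\times N$ matrices $Z_c$ with $\|Z_c\|\le R$ and
$\|\sum\mathbb EZ_c^2\|\le v$. It bounds the probability that
$\|\sum Z_c\|\ge\eta$ by $2N\exp(-\eta^2/(2v+2R\eta/3))$. Apply it to
$Z_c=(\xi_c/p-1)x_cx_c^\top$, where $x_c$ are the columns of $X$, with
$R=3/\Theta$ and $v=27/\Theta$.
\end{proof}

The second lemma finds large entries by hashing and bit testing \cite{CM}.

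\begin{lemma}[Recovery of large entries]\label{lem:recover}
Let $s\ge1$ and $0<\eta\le1/2$. There is a random $0$--$1$ matrix $\Phi$ with $n$
rows and $O(s\Lambda^2/\eta)$ columns, generated in $n\poly(s\Lambda/\eta)$
operations, with the following property. Fix $x\in\R^n$ and $\tau>0$ with
$\sum_c\min(|x_c|,\tau)\le s\tau$. From $x^\top\Phi$ one can list, in
$\poly(s\Lambda/\eta)$ operations, the nonzero entries of a vector $\wt x$ such
that $\|\wt x-x\|_\infty\le\eta\tau$, except with probability $ne^{-\Lambda}$.
\end{lemma}

\begin{proof}
Draw and store $O(\Lambda)$ independent uniform maps from the indices to
$\lceil8s/\eta\rceil$ buckets. For every map, bucket and binary digit position,
$\Phi$ records two partial sums of $x$ over the bucket: one over the indices with
digit $0$ in that position, and one over those with digit $1$.

Call a map good for $c$ if the other indices $c'$ in the bucket of $c$ satisfy
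$\sum\min(|x_{c'}|,\tau)\le\eta\tau$. Since $\eta<1$, this implies
$\sum|x_{c'}|\le\eta\tau$. By Markov's inequality a map is good for $c$ with
probability at least $7/8$. By Hoeffding's inequality, except with probability
$ne^{-\Lambda}$, every $c$ has a strict majority of good maps.

Each bucket proposes one candidate index, whose digit in each position is the one
with the larger absolute partial sum. If $|x_c|>\eta\tau$, then every map good for
$c$ proposes $c$. For each candidate $c$, let $\wt x_c$ be the median, over the
maps, of the sum over its bucket. This is within $\eta\tau$ of $x_c$. Set all
other entries to zero.
\end{proof}

\section{General multilevel theory}\label{sec:general}

The levels of our solver are the shifted matrices $A+\mu_jI$, for a rapidly
decreasing sequence $\mu_j$. Passing from one level to the next requires a cheap
approximation of a resolvent. Sections~\ref{sec:blocks}--\ref{sec:compress} show
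that any matrix of moderate absolute norm can be approximated cheaply from a few
products. Section~\ref{sec:cycle} combines such approximations into a W-cycle,
and Section~\ref{sec:cost} bounds the total cost.

In Sections~\ref{sec:blocks}--\ref{sec:compress}, ``with high probability'' means
except with probability $\poly(n\Lambda)e^{-\Lambda}$. Each randomized step uses
fresh randomness.

\subsection{Reduction to bounded row and column sums}\label{sec:blocks}

A bound on $\absn M$ does not give comparable bounds on the row and column sums of
$|M|$. We first compute a block partition on which Schur's test is effective.

\begin{lemma}[Block partition]\label{lem:blocks}
Let $M\in\R^{n\times n}$ satisfy $\absn M\le\beta$. With $O(\Lambda^2)$ products
with $M$ and $M^\top$ and $n\poly(\Lambda)$ further operations, one can partition
the rows and the columns into $O(\Lambda)$ classes each, so that the following
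holds with high probability. Each block $N$ of $M/(8\beta)$ satisfies
\begin{equation}\label{eq:block}
 \|N\|_\infty\le\alpha,\qquad \|N\|_1\le\gamma,\qquad\alpha\gamma=1,
\end{equation}
with known numbers $\alpha,\gamma$ depending on the block.
\end{lemma}

\begin{proof}
Let $H=\left[\begin{smallmatrix}0&|M|\\|M|^\top&0\end{smallmatrix}\right]$, so
$\|H\|\le\beta$. If $x\ge0$ and $\xi$ has independent standard Cauchy entries, then
$(M\diag(x)\xi)_a$ is distributed as $(|M|x)_a$ times a standard Cauchy variable
\cite{Indyk}. The absolute value of such a variable has median $1$. Take $3/2$
times the entrywise median of the absolute values of $O(\Lambda)$ samples, and do
the same with $M^\top$. For any $x\ge0$ in $\R^{2n}$, this gives with high
probability a vector $e(x)$ such that $Hx\le e(x)\le2Hx$.

Set $x^0=\mathbf1$ and $x^{i+1}=e(x^i)/(4\beta)$. Then $Hx^i\le4\beta x^{i+1}$ and
$\|x^{i+1}\|\le\|x^i\|/2$. For $m=\lceil\log_2\sqrt{2n}\rceil$ we thus have
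$x^m\le x^0$. Hence $w=\sum_{i<m}x^i$ satisfies
\[
 \mathbf1\le w\le2\sqrt{2n}\,\mathbf1,\qquad Hw\le4\beta w .
\]
The two halves of $w$ assign weights to the rows and columns of $M$. Group the
indices by the interval $[2^i,2^{i+1})$ containing their weight. The block of $|M|$
with row class $i$ and column class $j$ has row sums at most $8\beta2^{i-j}$ and
column sums at most $8\beta2^{j-i}$.
\end{proof}

We pad each block with zeros to size $n\times n$. A product with a block costs one
product with $M$.

\subsection{Compression of one magnitude layer}\label{sec:layer}

Small entries of a block cannot simply be dropped. For instance, the matrix with
all entries $1/n$ has norm one. We therefore treat each range of magnitudes
separately. Let
\[
 c_\tau(x)=\max(-\tau,\min(\tau,x)),\qquad f_\tau=c_{2\tau}-c_\tau .
\]
The function $f_\tau$ is $1$-Lipschitz, vanishes on $[-\tau,\tau]$, and satisfies
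$|f_\tau(x)|\le\min(|x|,\tau)$. We apply it to matrices entrywise. The next proof
rests on the fact that one sampling rate is both high enough to preserve
$f_\tau(N)$ in norm and low enough for its sampled entries to be recovered.

\begin{lemma}[One layer]\label{lem:layer}
Let $N$ satisfy \eqref{eq:block}, and let $\tau>0$ and $0<\zeta\le1$. With
$\poly(\Lambda/\zeta)$ products with $N$ and $N^\top$ and $n\poly(\Lambda/\zeta)$
further operations, one can construct a linear operator $\wt Y$ such that
$\|\wt Y-f_\tau(N)\|\le\zeta$ with high probability. A product with $\wt Y$ or
$\wt Y^\top$ costs $n\poly(\Lambda/\zeta)$ operations.
\end{lemma}

\begin{proof}
Write $Y=f_\tau(N)$ and $U=\min(|N|,\tau)$. Then $|Y|\le U\le|N|$ and $\|Y\|\le1$.
Let $\eta\le1/2$ be chosen below, and put
\[
 \Theta=56\Lambda/\eta^2,\qquad p=\min(1,\Theta\tau\gamma),\qquad
 q=\min(1,\Theta\tau\alpha).
\]
Select columns with independent indicators $\xi_c$ of mean $p$, and rows with
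independent indicators $\xi_a'$ of mean $q$. Define $S=p^{-1/2}\diag(\xi)$,
$S'=q^{-1/2}\diag(\xi')$, and
\[
 C=YS,\qquad R=S'Y,\qquad W=S'YS .
\]

\emph{Sampled sums.} With high probability, for all $a$ and $c$,
\begin{equation}\label{eq:sums}
 \sum_{c'}\xi_{c'}U_{ac'}\le2p\alpha\le2\Theta\tau,\qquad
 \sum_{a'}\xi'_{a'}U_{a'c}\le2q\gamma\le2\Theta\tau .
\end{equation}
Indeed, the first bound is immediate if $p=1$. Otherwise the summands lie in
$[0,\tau]$ and the mean is at most $p\alpha=\Theta\tau$, so by the Chernoff bound
it fails with probability at most $e^{-\Theta/3}$. The second bound is symmetric.

By \eqref{eq:sums}, $US$ has row sums at most $2\alpha\sqrt p$ and column sums at
most $\gamma/\sqrt p$. The matrix $S'U$ obeys the symmetric bounds. The matrix
$S'US$ has row sums at most $2\alpha\sqrt{p/q}$ and column sums at most
$2\gamma\sqrt{q/p}$. Schur's test gives
\begin{equation}\label{eq:three}
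 \|US\|,\ \|S'U\|,\ \|S'US\|\le2 .
\end{equation}
In particular $C$, $R$ and $W$ have norm at most $2$.

\emph{Recovery.} By \eqref{eq:sums}, Lemma~\ref{lem:recover} applies with
$s=2\Theta$ to every row of $N\diag(\xi)$. The one product $N\diag(\xi)\Phi$
supplies the data for all rows. We thus obtain the selected columns of $N$ with
entrywise error at most $\eta\tau$, as a matrix with $n\poly(\Lambda/\eta)$
nonzeros. Products with $N^\top$ give the selected rows in the same way.

Apply $f_\tau$ to the recovered entries. The resulting error is zero where
$|N_{ac}|\le\tau/2$ and at most $\eta\tau$ elsewhere, so it is at most
$2\eta U_{ac}$. After scaling by $S$ and $S'$, \eqref{eq:three} shows that we have
sparse matrices $\wt C$, $\wt R$ and $\wt W=S'\wt C$ within $4\eta$ of $C$, $R$ and
$W$ in norm.

\emph{Two products.} Let $F=YY^\top$. The columns of $Y$ have squared norm at most
$\tau\gamma$, which equals $p/\Theta$ if $p<1$. Lemma~\ref{lem:sample} gives
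$\|CC^\top-F\|\le\eta$ with high probability. If $p=1$ there is no error.

Now fix $\xi$ satisfying the first bound in \eqref{eq:sums}. The matrix $[C\ \ Y]$
has norm at most $3$. Its rows have squared norm at most
$(\tau/p)\,2p\alpha+\tau\alpha=3\tau\alpha$, which equals $3q/\Theta$ if $q<1$.
Apply Lemma~\ref{lem:sample} to its transpose, with $S'$, and take the
off-diagonal block. This gives $\|W^\top R-C^\top Y\|\le\eta$ with high
probability, again trivially if $q=1$. Therefore $\|CW^\top R-FY\|\le3\eta$, and
\begin{equation}\label{eq:two}
 \|\wt C\wt C^\top-F\|=O(\eta),\qquad
 \|\wt C\wt W^\top\wt R-FY\|=O(\eta).
\end{equation}

\emph{Reconstruction.} Take $m=\lceil4/\zeta^2\rceil$ and define, in factored form,
\[
 \wt Y=\sum_{i=0}^{m-1}(I-\wt C\wt C^\top)^i\,\wt C\wt W^\top\wt R .
\]
Its exact counterpart is $\sum_{i<m}(I-F)^iFY=Y-(I-F)^mY$, and
\[
 \|(I-F)^mY\|\le\max_{0\le\sigma\le1}\sigma(1-\sigma^2)^m\le m^{-1/2}\le\zeta/2 .
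\]
Since $\|I-F\|\le1$, \eqref{eq:two} implies that the two sums differ by
$O(m^2\eta)$ whenever $m\eta\le1$. Choosing $\eta$ to be a small absolute multiple
of $\zeta/m^2$ completes the proof.
\end{proof}

\subsection{Compression of matrices with bounded absolute norm}\label{sec:compress}

\begin{theorem}[Compression]\label{thm:compress}
Let $\absn M\le\beta$, where $\beta\ge1$, and let $0<\varepsilon,\varphi\le1/2$.
There is $P=\poly(\beta\varepsilon^{-1}\log(n/\varphi))$ such that the following
holds. With $P$ products with $M$ and $M^\top$ and $nP$ further operations, one
can construct a linear operator $\wt M$ that satisfies
$\|\wt M-M\|\le\varepsilon$ with probability at least $1-\varphi$. A product with
$\wt M$ or $\wt M^\top$ costs $nP$ operations and does not access $M$.
\end{theorem}

\begin{proof}
Let $\Lambda$ be a large absolute multiple of $\log(n\beta/(\varepsilon\varphi))$.
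Lemma~\ref{lem:blocks} writes $M/(8\beta)$ as a sum of $O(\Lambda^2)$ blocks $N$,
whose entries are at most $\min(\alpha,\gamma)\le1$ in absolute value. For each
block,
\[
 N=\sum_{i=1}^{m}f_{2^{-i}}(N)+c_{2^{-m}}(N),\qquad
 \|c_{2^{-m}}(N)\|\le n2^{-m}.
\]
For some $m=O(\Lambda)$ the remainders of all blocks sum to at most
$\varepsilon/(16\beta)$ in norm. Apply Lemma~\ref{lem:layer} to the $O(\Lambda^3)$
layers, with $\zeta$ a small multiple of $\varepsilon/(\beta\Lambda^3)$. Sum the
results and multiply by $8\beta$. The total failure probability is
$\poly(n\Lambda)e^{-\Lambda}\le\varphi$.
\end{proof}

\subsection{A W-cycle over shifts}\label{sec:cycle}

The cost in Theorem~\ref{thm:compress} is polynomial in $1/\varepsilon$, so we
cannot afford accuracy $1/\kappa$. The following cycle prevents much larger
errors from accumulating.

Assume $\|A\|\le1$, $\|A^{-1}\|\le\kappa$ and $\beta(A)\le\beta$, where
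$\kappa\ge2$ and $\beta\ge1$. Define
\[
 \rho=\max\bigl(\beta,2^{\sqrt{\log_2\kappa}}\bigr),\qquad
 \delta=\frac1{16\rho^2\beta^4},\qquad
 \mu_j=\delta^{-1}\rho^{-j},\qquad A_j=A+\mu_jI .
\]
The transfer between consecutive levels is $C_j:=A_{j+1}^{-1}A_j$. From
\[
 C_j=I+(\rho-1)\mu_{j+1}A_{j+1}^{-1},\qquad
 C_j^{-1}=I-(1-\rho^{-1})\mu_jA_j^{-1},
\]
we obtain
\begin{equation}\label{eq:transfer}
 \absn{C_j}\le\rho\beta,\qquad\|C_j^{-1}\|\le2\beta .
\end{equation}
Given approximations $\wt C_j$ of the transfers, define $B_0=\delta I$ and
\begin{equation}\label{eq:cycle}
 B_{j+1}=\wt C_jB_j+\wt C_jB_j\bigl(I-A_{j+1}\wt C_jB_j\bigr).
\end{equation}
Thus $B_{j+1}$ consists of two stationary iterations for $A_{j+1}$ with
preconditioner $\wt C_jB_j$. It calls $B_j$ twice, and $B_{j+1}^\top$ likewise
calls $B_j^\top$ twice. Write $\mathcal E_j=I-B_jA_j$, and note that
$\|\mathcal E_0\|=\delta\|A\|\le\delta$.

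\begin{lemma}[Error propagator bound]\label{lem:step}
If $\|\mathcal E_j\|\le\delta$ and $\|\wt C_j-C_j\|\le\delta$, then
$\|\mathcal E_{j+1}\|\le\delta$.
\end{lemma}

\begin{proof}
Since $B_jA_{j+1}=(I-\mathcal E_j)C_j^{-1}$,
\[
 I-\wt C_jB_jA_{j+1}
 =C_j\mathcal E_jC_j^{-1}+(C_j-\wt C_j)(I-\mathcal E_j)C_j^{-1}.
\]
By \eqref{eq:transfer} this has norm at most
$2\rho\beta^2\delta+4\beta\delta\le4\rho\beta^2\delta=\sqrt\delta$. Its square is
$\mathcal E_{j+1}$.
\end{proof}

The next lemma shows that each level can be used to construct the following one.

\begin{lemma}[Setup of one level]\label{lem:setup}
Suppose $\|\mathcal E_j\|\le\delta$, and let $0<\varphi\le1/2$. For some
$P=\poly(\rho\log(n/\varphi))$, one can construct $\wt C_j$ from $P$ products with
$A,B_j$ and their transposes and $nP$ further operations, so that
$\|\wt C_j-C_j\|\le\delta$ with probability at least $1-\varphi$. A product with
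$\wt C_j$ or $\wt C_j^\top$ costs $nP$ operations.
\end{lemma}

\begin{proof}
The matrix $N=B_jA_{j+1}=(I-\mathcal E_j)C_j^{-1}$ has singular values in
$[1/(2\rho\beta),4\beta]$, and $NC_j=B_jA_j$. Put $F=I-N^\top N/(16\beta^2)$, so
that $\|F\|\le1-1/(64\rho^2\beta^4)$. Then
\[
 \wh C:=\frac1{16\beta^2}\sum_{i=0}^{m-1}F^iN^\top B_jA_j=(I-F^m)C_j .
\]
For some $m=O(\rho^6\log(n\rho))$ we have $\|\wh C-C_j\|\le\delta/(2n)$. Hence
$\absn{\wh C}\le2\rho\beta$ by \eqref{eq:schur} and \eqref{eq:transfer}. The first
expression for $\wh C$ lets us multiply exactly by $\wh C$ and $\wh C^\top$ using
$O(m)$ products with $A,B_j$ and their transposes. Apply
Theorem~\ref{thm:compress} to $\wh C$ with $\varepsilon=\delta/2$.
\end{proof}

\subsection{General convergence and complexity}\label{sec:cost}

\begin{theorem}[Main theorem]\label{thm:main}
There are an absolute constant $c$ and a randomized algorithm with the following
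property. Its input consists of $\kappa\ge2$, $\beta\ge1$, and routines of cost
$\mathsf T$ for multiplying by $A$ and $A^\top$, where $A\in\R^{n\times n}$
satisfies $\|A\|\le1$, $\|A^{-1}\|\le\kappa$ and $\beta(A)\le\beta$. With
probability at least $1-1/n$, it constructs a linear operator $B$ such that
\[
 \|I-BA\|\le\tfrac14 .
\]
The construction, and each product with $B$ or $B^\top$, take
\begin{equation}\label{eq:cost}
 O\bigl(\mathsf T\,(\beta\log n)^c\,2^{c\sqrt{\log\kappa}}\bigr)
\end{equation}
operations. In particular, $O(\log(1/\varepsilon))$ steps of
$x\leftarrow x+B(b-Ax)$, started at zero, solve $Ax=b$ to relative error
$\varepsilon$.
\end{theorem}

\begin{proof}
Let $J$ be the first index with $\mu_J\le1/(8\kappa)$. Since
$8/\delta\le\rho^{13}$, we have $J\le\sqrt{\log_2\kappa}+14$. Apply
Lemmas~\ref{lem:setup} and \ref{lem:step} for $j=0,\dots,J-1$, with
$\varphi=1/(nJ)$. With probability at least $1-1/n$ every step succeeds, and then
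$\|\mathcal E_J\|\le\delta\le1/64$.

Take $B=B_J$. We have $\|\mu_JA_J^{-1}\|\le\mu_J/(\kappa^{-1}-\mu_J)\le1/7$, so
\[
 \|I-BA\|=\|\mathcal E_J+(I-\mathcal E_J)\mu_JA_J^{-1}\|
 \le\delta+(1+\delta)/7<\tfrac14 .
\]

Let $P=\poly(\rho\log n)$ be the bound from Lemma~\ref{lem:setup}, and let $w_j$
be the cost of a product with $B_j$ or $B_j^\top$. By \eqref{eq:cycle},
$w_{j+1}\le2w_j+O(\mathsf TP)$, and hence $w_j=O(2^j\mathsf TP)$. The setup costs
$O(\sum_{j<J}P(w_j+\mathsf T))=O(2^J\mathsf TP^2)$. Both bounds have the form
\eqref{eq:cost}.
\end{proof}

\begin{corollary}[Condition-number bound]\label{cor:spd}
If $A$ is also SPD, one obtains with the same probability, and with costs of the
form \eqref{eq:cost}, a symmetric operator $B_{\rm s}$ such that
$\frac34A^{-1}\preceq B_{\rm s}\preceq\frac54A^{-1}$.
\end{corollary}

\begin{proof}
Let $B'=\sum_{i<m}(I-BA)^iB$. Then
$\|I-A^{1/2}B'A^{1/2}\|\le\sqrt\kappa\,4^{-m}$, which is at most $1/4$ for some
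$m=O(\log\kappa)$. Take the symmetric part of $B'$.
\end{proof}

To solve a given system, $\beta$ need not be known. One can try
$\beta=1,2,4,\dots$, limit each attempt to its predicted cost, and stop when the
residual is small enough. One may also apply the theorem to $D^{-1/2}AD^{-1/2}$
for a known positive diagonal $D$, such as $\diag(A)$ in the SPD case. The shifts
considered below then become $A+\mu D$.

\section{Concrete resolvent estimates for certain matrix classes}\label{sec:concrete}

By Theorem~\ref{thm:main}, a sparse system with $\kappa=n^{O(1)}$ and
$\beta(A)=n^{o(1)}$ can be solved in $\nnz(A)\,n^{o(1)}$ operations. It remains to
estimate $\beta(A)$. Section~\ref{sec:max} does so on arbitrary graphs from a
stability condition. Sections~\ref{sec:hidden} and \ref{sec:criteria} do so from
the existence of coarse spaces, and Section~\ref{sec:model} treats model problems.

\subsection{Matrices with stable relaxation}\label{sec:max}

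\begin{lemma}\label{lem:stable}
Suppose that the matrices $e^{-tA}$, $t\ge0$, have $1$- and $\infty$-norms at most
$\beta$. Alternatively, suppose the same of the matrices $(I-\theta A)^i$,
$i\ge0$, for some $\theta>0$. Then $\beta(A)\le\beta$.
\end{lemma}

\begin{proof}
In the two cases, $\mu(A+\mu I)^{-1}$ exists and equals, respectively,
\[
 \int_0^\infty\mu e^{-\mu t}e^{-tA}\,dt,\qquad
 \sum_{i\ge0}\frac{\theta\mu}{(1+\theta\mu)^{i+1}}(I-\theta A)^i .
\]
Both are averages of matrices whose absolute norm is at most $\beta$, by
\eqref{eq:schur}.
\end{proof}

Matrices with nonnegative diagonal that are diagonally dominant by rows and
columns satisfy the hypothesis with $\beta=1$, for small $\theta$. The lemma
replaces contractivity by boundedness. For example, a polynomially conditioned SPD
system is solvable in almost-linear time as soon as some Richardson iteration
never amplifies the maximum norm of the error by more than $n^{o(1)}$, however
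slowly that iteration converges.

\subsection{Matrices with unknown coarse grids}\label{sec:hidden}

From now on $A$ is SPD. The objects introduced here are used only in the analysis.

\begin{definition}[Aggregation hierarchy]\label{def:hier}
An aggregation hierarchy for $A$, of depth $L$ and growth $(g,d)$, consists of
partitions $\cP_0,\dots,\cP_L$ of $\{1,\dots,n\}$ into aggregates, together with a
graph on each $\cP_\ell$, such that:
\begin{enumerate}
\item[(i)] if $a_{pq}\ne0$, then the aggregates of $\cP_0$ containing $p$ and $q$
are equal or adjacent;
\item[(ii)] for $\ell<L$, each aggregate of $\cP_\ell$ lies in a parent in
$\cP_{\ell+1}$, and parents of adjacent aggregates are equal or adjacent;
\item[(iii)] $\cP_L$ has one aggregate;
\item[(iv)] in each graph, a ball of radius $r\ge1$ contains at most $gr^d$
aggregates.
\end{enumerate}
\end{definition}

Growth is measured separately in the graph of each level. The sizes and shapes of
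the aggregates are not restricted. Thus semicoarsening is allowed, with directions
that may vary with position and level.

For $\omega\in\cP_\ell$, let $N_r(\omega)$ be the union of the aggregates of
$\cP_\ell$ within distance $r$ of $\omega$. The overlap of $\omega$ is
$N_1(\omega)$. For a shift $\mu>0$ write $A_\mu=A+\mu I$, with inner product
$(\cdot,\cdot)_\mu$ and norm $\|\cdot\|_\mu$. Inequalities between operators that
are self-adjoint in this inner product are understood in it. Let $\Pi_\omega$ be
the $A_\mu$-orthogonal projector onto the vectors supported in $N_1(\omega)$, and
let
\[
 U_\ell=\sum_{\omega\in\cP_\ell}\Pi_\omega=M_\ell^{-1}A_\mu .
\]
Here $M_\ell$ is the overlapping additive Schwarz smoother at scale $\ell$.
Aggregates at distance more than $3$ have mutually orthogonal projectors. A greedy
coloring therefore gives
\begin{equation}\label{eq:nu}
 0\preceq U_\ell\preceq\nu I,\qquad\nu:=g3^d .
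\end{equation}

Our assumption says that at every scale the smoother is effective apart from a few
modes per aggregate.

\begin{assumption}\label{ass:main}
There are $k,K\ge1$ such that, for each $\mu>0$, some aggregation hierarchy of
depth at most $L$ and growth $(g,d)$ has the following properties. The aggregates
of $\cP_0$ have at most $k$ elements. For each level $\ell$ below the last, there
is a matrix $Q_\ell$ with $n$ rows such that $\rank Q_\ell(\omega,:)\le k$ for all
$\omega\in\cP_{\ell+1}$, and
\begin{equation}\label{eq:ass}
 (U_\ell v,v)_\mu\ge K^{-1}\|v\|_\mu^2\qquad\text{whenever }Q_\ell^\top v=0 .
\end{equation}
\end{assumption}

\begin{theorem}[Resolvent bound]\label{thm:hidden}
Under Assumption~\ref{ass:main},
\[
 \beta(A)\le C_d\sqrt k\,\bigl(gK(L+1)\log n\bigr)^{3(d+1)/2},
\]
where $C_d$ depends only on $d$.
\end{theorem}

\begin{proof}
Fix $\mu$ and its hierarchy, whose depth we may take to be $L$. Put
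\[
 E_\ell=I-U_\ell/\nu,\qquad t=\lceil K\nu\ln n\rceil,\qquad r=1+3t(L+1).
\]
By \eqref{eq:nu}, $0\preceq E_\ell\preceq I$. Moreover, $\Pi_\omega v$ vanishes
unless $A_\mu v$ is nonzero somewhere in $N_1(\omega)$. By (i) and (ii), one
application of $E_j$, $j\le\ell$, therefore extends a support by at most $3$ steps
in the graph of $\cP_\ell$.

\emph{An expansion into local terms.} Set $W_0=I$ and
$W_{\ell+1}=W_\ell E_\ell^t$. Then
\[
 I=W_{L+1}+\sum_{\ell=0}^LW_\ell(I-E_\ell^t)
 =W_{L+1}+\frac1\nu\sum_{\ell=0}^L\sum_{i=0}^{t-1}\sum_{\omega\in\cP_\ell}
 W_\ell\Pi_\omega E_\ell^i .
\]
Write $\Pi_\omega=Z_\omega Z_\omega^\top A_\mu$, where the columns of $Z_\omega$
are an $A_\mu$-orthonormal basis of its range. Multiply on the right by
$\mu A_\mu^{-1}$ and use $A_\mu E_\ell A_\mu^{-1}=E_\ell^\top$. This gives
\begin{equation}\label{eq:expand}
 \mu A_\mu^{-1}=\mu W_{L+1}A_\mu^{-1}
 +\frac1\nu\sum_{\ell,i,\omega}X_{\ell i\omega},\qquad
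 X_{\ell i\omega}=\mu\,(W_\ell Z_\omega)(E_\ell^iZ_\omega)^\top .
\end{equation}
Each $X_{\ell i\omega}$ is supported in $N_r(\omega)\times N_r(\omega)$.

Since $U_L=I$, we have $\|W_{L+1}\|_\mu\le(1-1/\nu)^t\le1/n$. Using
$\mu I\preceq A_\mu$, we get
$\|\mu W_{L+1}A_\mu^{-1}\|\le\|A_\mu^{1/2}W_{L+1}A_\mu^{-1/2}\|\le1/n$. By
\eqref{eq:schur}, the first term of \eqref{eq:expand} has absolute norm at most $1$.

\emph{The size of one term.} Again using $\mu I\preceq A_\mu$, we have
$\|\sqrt\mu\,E_\ell^iZ_\omega\|\le1$ and
\[
 \|X_{\ell i\omega}\|_F^2\le\sum_z\|W_\ell z\|_\mu^2 ,
\]
where $z$ runs over the columns of $Z_\omega$. For $\ell=0$ the sum is at most $gk$.

For $\ell\ge1$ the sum is at most $\sum_z\|E_{\ell-1}^tz\|_\mu^2$. Let $V$ be the
space of vectors supported in $N_r(\omega)$, and let $\wh E$ be the
$A_\mu$-orthogonal compression of $E_{\ell-1}$ to $V$. All iterates
$E_{\ell-1}^jz$ with $j\le t$ lie in $V$, so $E_{\ell-1}^tz=\wh E^tz$. The
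conditions $Q_{\ell-1}^\top v=0$ define a subspace of $V$ of codimension at most
$kgr^d$. By \eqref{eq:ass} and the min-max principle, at most $kgr^d$ eigenvalues
of $\wh E$ exceed $1-1/(K\nu)$. All its eigenvalues lie in $[0,1]$. Hence the sum
is at most $\operatorname{tr}\wh E^{2t}\le kgr^d+n\cdot n^{-2}$. In both cases,
\[
 \absn{X_{\ell i\omega}}\le\|X_{\ell i\omega}\|_F\le(2kgr^d)^{1/2}.
\]

\emph{Summation.} Each index belongs to at most $gr^d$ of the sets $N_r(\omega)$,
$\omega\in\cP_\ell$. For unit vectors $x,y$, the Cauchy--Schwarz inequality gives
\[
 \sum_{\omega\in\cP_\ell}y^\top|X_{\ell i\omega}|x
 \le(2kgr^d)^{1/2}\sum_{\omega\in\cP_\ell}
 \|y|_{N_r(\omega)}\|\,\|x|_{N_r(\omega)}\|
 \le\sqrt{2k}\,(gr^d)^{3/2}.
\]
Therefore $\absn{\mu A_\mu^{-1}}\le1+(L+1)(t/\nu)\sqrt{2k}\,(gr^d)^{3/2}$.
The claim follows from $t\le2K\nu\ln n$.
\end{proof}

Combining Theorems~\ref{thm:main} and \ref{thm:hidden} gives the black-box
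guarantee.

\begin{corollary}\label{cor:blackbox}
Let $A$ be SPD, normalized as in Theorem~\ref{thm:main} with $\kappa=n^{O(1)}$,
and suppose Assumption~\ref{ass:main} holds with $d$ fixed. If $g,k,K,L$ are
$n^{o(1)}$, then the setup and each cycle cost $\nnz(A)\,n^{o(1)}$ operations. If
they are polylogarithmic in $n$, the cost is $\nnz(A)\,2^{O(\sqrt{\log n})}$.
Neither the hierarchy nor the matrices $Q_\ell$ are part of the input.
\end{corollary}

\subsection{Spectral coarse spaces, approximation properties and V-cycles}
\label{sec:criteria}

We now derive Assumption~\ref{ass:main} from three familiar hypotheses. In each
case we are given a hierarchy of depth $L$ and growth $(g,d)$ whose finest
aggregates have at most $k$ elements, and $K\ge1$. The first criterion involves
only $A$, with no shifts.

\begin{lemma}[Spectral coarse spaces]\label{lem:pou}
For each $\ell<L$, let $D_\omega\ge0$, $\omega\in\cP_\ell$, be diagonal matrices
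supported in $N_1(\omega)$ that sum to $I$. Suppose that
$\rank Q_\ell(\omega',:)\le k$ for all $\omega'\in\cP_{\ell+1}$, and
\begin{equation}\label{eq:pou}
 \sum_{\omega\in\cP_\ell}\|D_\omega v\|_A^2\le K\|v\|_A^2
 \qquad\text{whenever }Q_\ell^\top v=0 .
\end{equation}
Then Assumption~\ref{ass:main} holds.
\end{lemma}

\begin{proof}
Since $\sum_\omega D_\omega^2\le I$, inequality \eqref{eq:pou} remains true with
$A_\mu$ in place of $A$. For $Q_\ell^\top v=0$ we obtain
\[
 \|v\|_\mu^2=\sum_\omega(\Pi_\omega v,D_\omega v)_\mu
 \le(U_\ell v,v)_\mu^{1/2}\sqrt K\,\|v\|_\mu .\qedhere
\]
\end{proof}

Inequality \eqref{eq:pou} is what local eigenproblems provide. Let
$\wt A_\omega\succeq0$ be supported on $N_1(\omega)$, with
$\sum_\omega\wt A_\omega\preceq A$. Then \eqref{eq:pou} holds if $Q_\ell$ collects
the eigenvectors with positive eigenvalues of the matrices
$D_\omega AD_\omega-K\wt A_\omega$. If the children of each parent contribute at
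most $k$ vectors in total, the rank bound holds with $gk$ in place of $k$. These
are the pencils of GenEO \cite{GenEO} with cutoff $K$. Boolean $D_\omega$ give the
pencils analyzed in \cite{KSA}.

\begin{lemma}[Weak approximation property]\label{lem:wap}
Suppose that for each $\mu>0$ and $\ell<L$ there is an interpolation matrix $P$
with $\rank P(\omega,:)\le k$ for all $\omega\in\cP_{\ell+1}$, and
\[
 \min_{v_c\in\range(P)}\|v-v_c\|_{M_\ell}^2\le K\|v\|_\mu^2
 \qquad\text{for all }v .
\]
Then Assumption~\ref{ass:main} holds with $gk$ in place of $k$.
\end{lemma}

\begin{proof}
Take $Q_\ell=A_\mu P$. Its rows in $\omega$ are combinations of the rows of $P$ in
$N_1(\omega)$, which gives the rank bound. If $Q_\ell^\top v=0$ and $v_c$ attains
the minimum, then
\[
 \|v\|_\mu^2=(A_\mu v)^\top(v-v_c)
 \le\|A_\mu v\|_{M_\ell^{-1}}\|v-v_c\|_{M_\ell}
 \le(U_\ell v,v)_\mu^{1/2}\sqrt K\,\|v\|_\mu .\qedhere
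\]
\end{proof}

For the third criterion, call a family $\mathcal V$ of nonzero subspaces
\emph{$k$-local} if each $V\in\mathcal V$ is attached to an aggregate $\omega$ of
some level and is supported in $N_1(\omega)$, and the dimensions attached to any
one aggregate sum to at most $k$. Let $\Pi_V$ be the $A_\mu$-orthogonal projector
onto $V$. A \emph{cycle with $m$ visits} has error propagator
\[
 E=(I-T_s)\cdots(I-T_1),\qquad
 T_i=\zeta_i\sum_{V\in\mathcal V_i}\Pi_V\preceq I,\quad 0<\zeta_i\le1,
\]
where each $V\in\mathcal V$ belongs to at most $m$ of the subfamilies
$\mathcal V_i$. Galerkin V-cycles with Gauss--Seidel, multiplicative Schwarz, or
suitably damped Jacobi or additive Schwarz smoothing have this form.

\begin{lemma}[V-cycles]\label{lem:vcycle}
Suppose that for each $\mu>0$ some $k$-local family satisfies
\begin{equation}\label{eq:frame}
 \sum_{V\in\mathcal V}\Pi_V\succeq K^{-1}I .
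\end{equation}
Then Assumption~\ref{ass:main} holds with $k'=(L+1)\nu k$ and $k'K$ in place of
$k$ and $K$. If a cycle with $m$ visits has $\|E\|_\mu^2\le1-1/K_0$, then
\eqref{eq:frame} holds with $K=4mK_0$.
\end{lemma}

\begin{proof}
Let $Q_\ell$ be $A_\mu$ times the matrix of basis vectors of all subspaces attached
to levels above $\ell$. A column attached to $\omega'$ is supported in
$N_2(\omega')$. Each level thus contributes at most $g2^dk\le\nu k$ columns that
are nonzero on a given aggregate of $\cP_{\ell+1}$.

If $Q_\ell^\top v=0$, then $\Pi_Vv=0$ for all these subspaces. Now let $j\le\ell$
and $\omega\in\cP_\ell$. The subspaces attached to level-$j$ aggregates inside
$\omega$ lie in the range of $\Pi_\omega$. Summing over them,
\[
 \sum_V\|\Pi_Vv\|_\mu^2=\sum_V\|\Pi_V\Pi_\omega v\|_\mu^2
 \le k\,(U_j\Pi_\omega v,\Pi_\omega v)_\mu\le k\nu\|\Pi_\omega v\|_\mu^2 .
\]
Summing over $j$ and $\omega$ and using \eqref{eq:frame} gives
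$K^{-1}\|v\|_\mu^2\le k'(U_\ell v,v)_\mu$.

For the last claim, let $v_0=v$, $v_i=(I-T_i)v_{i-1}$ and
$\Delta=\|v\|_\mu^2-\|v_s\|_\mu^2$. Since $2T_i-T_i^2\succeq T_i$, we have
$\Delta\ge\sum_i(T_iv_{i-1},v_{i-1})_\mu$. Consequently
\[
 \Delta\le2(v,v-v_s)_\mu=2\sum_i(v,T_iv_{i-1})_\mu
 \le2\Bigl(\sum_i(T_iv,v)_\mu\Bigr)^{1/2}\Delta^{1/2}.
\]
Thus $K_0^{-1}\|v\|_\mu^2\le\Delta\le4m\sum_V(\Pi_Vv,v)_\mu$.
\end{proof}

Condition \eqref{eq:frame} is equivalent to the existence, for every $v$, of a
splitting $v=\sum v_V$ with $v_V\in V$ and $\sum\|v_V\|_\mu^2\le K\|v\|_\mu^2$
\cite[Thm.~4.4]{XZ}. It therefore passes between spectrally equivalent matrices,
with $K$ multiplied by their relative condition number.

\subsection{Model problems}\label{sec:model}

We illustrate the criteria on versions of the three operators tested in
\cite{KSA}. In this subsection the domain is fixed, the meshes are shape regular
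and quasi-uniform with maximal diameter $h$, and the standard bases are used.
Constants may depend on the domain and the mesh regularity.

\begin{corollary}[$H(\operatorname{div})$ and $H(\operatorname{curl})$]
Discretize $(a\operatorname{curl}u,\operatorname{curl}v)+(bu,v)$ by N\'ed\'elec
elements, or $(a\operatorname{div}u,\operatorname{div}v)+(bu,v)$ by
Raviart--Thomas elements, of fixed degree, on uniform refinements of a fixed
tetrahedral mesh of a convex polyhedron. Suppose the measurable coefficients $a,b$
are within fixed factors of constants $a_0,b_0>0$, with $a_0/b_0\le n^{O(1)}$. Then
the setup and each cycle cost $n2^{O(\sqrt{\log n})}$ operations.
\end{corollary}

\begin{proof}
For constant coefficients, Arnold, Falk and Winther \cite{AFW} prove that the
V-cycle with vertex-patch Schwarz smoothing contracts in energy, uniformly in $h$,
the number of levels and both coefficients. The mass matrix is spectrally
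equivalent to a multiple of $I$. Hence each $A_\mu$ is uniformly equivalent to a
constant-coefficient matrix. By the last claim of Lemma~\ref{lem:vcycle} and the
remark after it, the patch spaces of all levels, together with the coarsest space,
satisfy \eqref{eq:frame} with $K=O(1)$.

Aggregate the unknowns by nested cubes of side $2^\ell h$, and call two aggregates
adjacent if their cubes are within distance $C2^\ell h$. For a suitable constant
$C$ this is a hierarchy with $d=3$, $g=O(1)$ and $L=O(\log n)$, for which the
family is $O(1)$-local. Finally, $\kappa\lesssim1+a_0/(b_0h^2)$. Apply
Lemma~\ref{lem:vcycle} and Corollary~\ref{cor:blackbox}.
\end{proof}

In the last example the aggregates have unbounded aspect ratio and are not aligned
with the mesh.

\begin{corollary}[Rotated anisotropic diffusion]
Let $(s,y)$ be orthonormal coordinates in the plane. Discretize the energy
$a(u)=\|\partial_su\|^2+\sigma\|\partial_yu\|^2$ on a polygon by continuous
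piecewise linear functions vanishing on the boundary. Suppose every mesh edge makes
an angle of at least a fixed $\theta_0>0$ with the $s$-axis. Then the setup and
each cycle cost $n2^{O(\sqrt{\log n})}$ operations, uniformly in $\sigma\in[0,1]$.
\end{corollary}

\begin{proof}
Extend finite element functions $u$ by zero, and take all norms in $L^2(\R^2)$.
The jump of $\nabla u$ across an edge is normal to that edge. It is therefore at
most $1/\sin\theta_0$ times the jump of $\partial_su$. Elementwise integration by
parts and the trace inequality give
\[
 |(\nabla u,\nabla w)|\lesssim\|\partial_su\|\bigl(h^{-1}\|w\|+\|\nabla w\|\bigr),
 \qquad w\in H^1(\R^2).
\]
Let $\bar u$ be the Fourier truncation of $u$ to frequencies of modulus at most
$1/h$. Take in turn $w=u$ (with the inverse inequality), $w=u-\bar u$ and
$w=-\Delta\bar u$. We obtain
\begin{equation}\label{eq:aniso}
 \|\nabla u\|^2\lesssim h^{-1}\|\partial_su\|\,\|u\|,\qquad
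 \|u-\bar u\|\lesssim h\|\partial_su\|,\qquad
 \|\partial_y^2\bar u\|\lesssim h^{-1}\|\partial_su\| .
\end{equation}

Place the polygon in the positive quadrant. On level $\ell$, tile the plane by
half-open boxes anchored at the origin, of length $H=2^\ell h$ in $s$ and $H'$ in
$y$. Here $H'$ is the smallest number $2^jh$ with
$H'\ge\max(\sqrt{hH},\sqrt\sigma H)$, so $h\le H'\le H$. The aggregates are the
nonempty sets of interior nodes in one box. Two are adjacent if their box indices
differ by at most $2$ in each direction. This is a hierarchy of growth $(25,2)$ and
depth $O(\log n)$. Its finest aggregates have bounded size, and each box has at
most four children.

Let $\pi$ be the $L^2$ projector onto the functions of the form $c_0+c_1y$ on each
box. The condition $\pi u=0$ defines a matrix $Q_\ell$ of bounded rank on each
aggregate of $\cP_{\ell+1}$. If $\pi u=0$, one-dimensional Poincar\'e inequalities
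and \eqref{eq:aniso} give
\begin{equation}\label{eq:poinc}
\begin{aligned}
 \|u\|&\le\|u-\bar u\|+\|(I-\pi)\bar u\|\\
 &\lesssim H\|\partial_su\|
 +\min\bigl(H'\|\partial_y\bar u\|,\,H'^2\|\partial_y^2\bar u\|\bigr)
 \lesssim H\,a(u)^{1/2}.
\end{aligned}
\end{equation}

Take a smooth nonnegative tensor-product partition of unity, with one function for
each box, supported in the surrounding $3\times3$ block. Assign each function to
an aggregate in its block, discarding it if there is none. Let $\chi_\omega$ be the
sum of the functions assigned to $\omega$. The $\chi_\omega$ sum to one at every
interior node, have bounded overlap, and satisfy
\[
 |\partial_s\chi_\omega|\lesssim1/H,\qquad|\nabla\chi_\omega|\lesssim1/H',\qquad
 |\nabla^2\chi_\omega|\lesssim1/H'^2 .
\]
Let $D_\omega u$ be the nodal interpolant of $\chi_\omega u$. Then $D_\omega$ is
diagonal and supported in $N_1(\omega)$. The elementwise interpolation estimate
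and the product rule yield
\[
 \sum_\omega a(D_\omega u)\lesssim a(u)
 +\Bigl(\frac1{H^2}+\frac\sigma{H'^2}+\frac{h^2}{H'^4}\Bigr)\|u\|^2
 +\frac{h^2}{H'^2}\|\nabla u\|^2
 \lesssim a(u)+\frac{\|u\|^2}{H^2}.
\]
The last step uses the definition of $H'$ and the first bound in
\eqref{eq:aniso}. Together with \eqref{eq:poinc}, this is \eqref{eq:pou} with
$K=O(1)$. The Poincar\'e inequality in $s$ gives $\kappa\lesssim h^{-2}$. Apply
Lemma~\ref{lem:pou} and Corollary~\ref{cor:blackbox}.
\end{proof}

\section{Comparison with existing solver theory}\label{sec:compare}

Specialized methods are faster than ours on several of the classes above. The
comparison here concerns which matrices are covered and what the solver must be
told. We also record the origins of the techniques.

\paragraph{AMG and spectral domain decomposition.}
The bounds in \cite{KSA,GenEO}, and multilevel extensions such as \cite{AGJT},
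hold for given subdomains and do not bound the total work. The analyses in
\cite{VBM,AFW} concern a hierarchy that is supplied or built from supplied
information. In Corollary~\ref{cor:blackbox}, such a hierarchy only has to exist.

\paragraph{Laplacian solvers.}
The algorithms of \cite{ST,KLPSS,Cohen} sparsify matrices that remain diagonally
dominant, in a scalar or block sense, throughout the computation. The finite
element reduction of \cite{BHV} approximates scalar diffusion by such a matrix.
Jambulapati et al.\ \cite{JLMSST} treat perturbed Laplacians and inverse
$\mathsf M$-matrices in about $n^2$ operations. Chains of decreasing shifts are
known from \cite{KLMMS,JLMSST}, and the balance between depth and accuracy in
Section~\ref{sec:cycle} follows the almost-linear recursion of Cohen et al.\
\cite{Cohen}. The new ingredient is Theorem~\ref{thm:compress}, which takes the
place of graph sparsification and needs no sign structure.

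\paragraph{Structured approximation of inverses.}
Operator-adapted wavelets and sparse Cholesky factorizations give nearly linear
algorithms for elliptic problems with known geometry \cite{Owhadi,SSO}. Recovery
of inverses and hierarchical matrices from products also uses coordinates or a
cluster tree \cite{LLY,SO,Yes}. Sparse recovery from products needs neither
\cite{PN,MR}, but it seeks large entries, and at small shifts most entries of a
resolvent are tiny and collectively important. Lemma~\ref{lem:layer} combines
sparse recovery with two-sided sampling in the spirit of \cite{FKV,RV}. The proof
of Theorem~\ref{thm:hidden} uses localization by Schwarz iteration, as in
\cite{KY}, and a local dimension count related to \cite{BH}. The absolute norm
appears in the work of Schild, Rao and Srivastava on electrical flows \cite{SRS}.

\paragraph{Dependence on $\beta$.}
Every SPD matrix has $\beta(A)\le\sqrt n$, by \eqref{eq:schur}. Solving
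polynomially conditioned SPD systems to inverse polynomial accuracy can require
$n^{1-o(1)}$ products \cite{BHSW}. Hence the factor $\beta^c$ in \eqref{eq:cost}
cannot be replaced by $\beta^{o(1)}$ in this access model.

\section{Conclusion}\label{sec:conclusion}

Polynomially conditioned systems whose scaled resolvents are bounded in the
absolute norm can be solved in almost-linear time from matrix-vector products.
Stable relaxation implies such a bound. So does the existence of small spectral
coarse spaces at every scale, or of V-cycles that are robust under shifts, on an
unknown and possibly anisotropic hierarchy.

The results have three limitations. The overhead is subpolynomial rather than
polylogarithmic, and we have not analyzed rounding errors. The solver is not a
Galerkin method, so the theory does not bound the cost of LS-AMG-DD itself.
Finally, Theorem~\ref{thm:hidden} uses polynomial growth, and
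Lemmas~\ref{lem:wap} and \ref{lem:vcycle}, unlike Lemma~\ref{lem:pou}, make
assumptions on every shift. We do not know whether a convergent sparse V-cycle for
$A$ alone always implies a fast black-box solver.

\end{document}
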